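\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\real}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dop}{\mathcal{D}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Bubble-sheet singularities]{Ricci flow through bubble-sheet singularities in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Ricci flow on a closed four-manifold can be continued through every Type I singularity whose tangent flows are the cylinders $S^2\times\real^2$ or $S^3\times\real$. We assume no symmetry or nondegeneracy, and the singular set need not be isolated. More generally, the flow can be continued whenever its blow-up limits are $\kappa$-solutions asymptotic to these cylinders or to the sphere. The continuation is a singular Ricci flow, obtained as a limit of flows with surgery. The surgery perforates the regions which look like $S^2\times\real^2$, and this forces all smaller scales to have uniformly positive isotropic curvature.
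\end{abstract}
\maketitle

\section{Introduction}
A solution of $\partial_tg=-2\Rc$ on a closed manifold stays smooth until its curvature becomes unbounded. In dimension three it can always be continued past that time \cite{P2,KL17,BK}. The continuation cuts along necks $S^2\times\real$. In dimension four one can cut along necks $S^3\times\real$ in the same way \cite{H97,CZ1}, but there is a second cylinder, the \emph{bubble sheet} $S^2\times\real^2$. A bubble sheet has no small cross section along which to cut.

Carson \cite{Car} constructed forward evolutions from a class of singular metrics with such ends. These metrics are close, at a prescribed rate, to doubly warped products with a monotone radius, and their evolutions are smooth. At a general bubble-sheet singularity the radius is a function of two variables about which little is known. Further singularities might then occur arbitrarily soon. In this paper we construct a continuation which passes through all of them.

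\subsection{Singular flows}
We use the Ricci flow spacetimes of \cite{KL17}. The integral curves of the time vector field are called worldlines, and the \emph{slice} of a point is its component in its time slice. Where $R>0$ we put $r=R^{-1/2}$. A \emph{backward path} is a finite concatenation of paths in slices and backward segments of worldlines. Its length is $\int(\sqrt R\,ds+R\,|dt|)$. Let $P(p,D)$ be the set reached from $p$ by backward paths of length less than $D$.

\begin{definition}\label{def:model}
A \emph{past} is a pointed spacetime $(\mathcal M,p)$ with $R>0$ and with no initial slice, such that the sets $P(p,D)$ are relatively compact and exhaust $\mathcal M$, and for some $C_0$
\begin{equation}\label{G}
|\Rm|\le2R,\qquad|\nabla r|+|\partial_tr^2|\le C_0,\qquad\inj\ge r/C_0.
\end{equation}
A \emph{model} is a past with $\Rm\ge0$ such that, for some function $\Gamma$ and all $q$ and $D$,
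\begin{equation}\label{Gamma}
R\le\Gamma(D)R(q)\quad\text{on }B(q,Dr(q)).
\end{equation}
A model is \emph{good} if the reduced volume based at any of its points is never less than $2/e$.
\end{definition}

The slices of a model are complete. The number $2/e$ is the Gaussian density of the bubble sheet. By \cite[\S11]{P1}, a $\kappa$-solution whose asymptotic soliton is $S^4$, $S^3\times\real$ or $S^2\times\real^2$ is a good model. We will see that good models obey universal estimates and are asymptotic to one of these three solitons.

\begin{definition}
A \emph{singular Ricci flow} on $[0,T']$ is a Ricci flow spacetime with closed initial slice such that $R$ is bounded below and proper, and such that along any sequence of points with $R\to\infty$ the rescaled spacetimes subconverge to a good model.
\end{definition}

Since $R$ is proper, a worldline can begin or end at an intermediate time only if $R\to\infty$ along it. So nothing appears or disappears at bounded curvature.

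\begin{theorem}\label{thm:typeI}
Let $(M^4,g(t))$, $t\in[0,T)$, be a closed Ricci flow with $|\Rm|\le C/(T-t)$. Suppose that every tangent flow at a singular point at time $T$ is $S^2\times\real^2$, $S^3\times\real$ or $S^4$. Then for some $T'>T$ there is a singular Ricci flow on $[0,T']$ which equals $g(t)$ for $t<T$.
\end{theorem}

We deduce this from the next theorem, which allows Type II singularities.

\begin{theorem}\label{thm:main}
Let $(M^4,g(t))$, $t\in[0,T)$, be a closed Ricci flow. Suppose that along every sequence of points with $|\Rm|\to\infty$ the flows, rescaled by $|\Rm|$, subconverge to a good model. Then for some $T'>T$ there is a singular Ricci flow on $[0,T']$ which equals $g(t)$ for $t<T$. It is a limit of Ricci flows with surgery, as the surgery scale tends to zero.
\end{theorem}

For an open set of initial metrics, the same construction passes through all singularities.

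\begin{theorem}\label{thm:thin}
There is an $\ep_*>0$ with the following property. Let $(M^4,g_0)$ be closed, and suppose that at every point it is $\ep_*$-close, after scaling, to $S^2\times\real^2$. Then there is a singular Ricci flow which starts from $g_0$ and exists until it becomes empty, in finite time.
\end{theorem}

For example, this applies to $g_\Sigma+a^2\phi^2g_{S^2}$ and its small perturbations, for any closed surface $\Sigma$, any smooth $\phi>0$ on $\Sigma$, and small $a$.

\subsection{Overview of the proofs}
We do not try to remove the thin part of the manifold. At regular time intervals we punch holes in the bubble sheets of a fixed size $h$, replacing $S^2\times D^2$ by $D^3\times S^1$. The rim of a hole has positive isotropic curvature. The strong maximum principle then shows that the isotropic curvature is uniformly positive at all scales below $h$. Only necks and round components remain to be dealt with.

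Two a priori estimates are needed. The first keeps the isotropic curvature almost nonnegative. Near the bubble sheet, Hamilton's ODE has a bad direction, in which the self-dual and anti-self-dual isotropic curvatures differ. We rule this direction out by comparing two Euler numbers over the $S^2$ fibers (Section \ref{sec:pinch}).

The second is bounded curvature at bounded distance. Perelman's proof uses that a region approaching a singular point is a tube, and this fails for bubble sheets. We use instead a local Harnack inequality, which converts growth of the scalar curvature along a geodesic into positive Ricci curvature. There is then more Ricci curvature than the second variation formula allows (Section \ref{sec:complete}).

Section \ref{sec:models} treats the models, Sections \ref{sec:surgery} and \ref{sec:control} define and control the surgery, and Sections \ref{sec:full} and \ref{sec:typeI} prove the theorems.

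\subsection{Some related results}
Surgery along necks is available under positive isotropic curvature \cite{H97,CZ1,Br1} and under rotational symmetry \cite{BHZ}. Smooth forward evolutions from particular singularities were constructed in \cite{ACK,Car,GS,KO}. We know of no earlier construction which passes through bubble-sheet singularities of arbitrary shape. For mean curvature flow, Sz\'ekelyhidi \cite{Sz} recently constructed flows with surgery which pass through all cylinders.

Haslhofer \cite{Has} formulated the canonical neighborhood problem for four-dimensional cylindrical singularities. Four-dimensional $\kappa$-solutions are classified in \cite{LQSW}, but we do not use this. We use two other recent results: a curvature inequality of Cao and Xie \cite{CX}, and, for Theorem \ref{thm:typeI} only, the asymptotics of ancient cylindrical flows due to Bamler and Lai \cite{BL}. The conformal bending in our surgery is Hamilton's \cite{H97}. The scheme of the canonical neighborhood argument is Perelman's \cite{P1,P2}, and the passage to a spacetime follows Kleiner and Lott \cite{KL17}.

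\subsection{Sharpness and further questions}
Haslhofer's conjectures \cite{Has} predict that the hypothesis of Theorem \ref{thm:main} holds whenever the tangent flows are the three solitons above. We prove this only in the Type I case. We do not prove that the continuation is unique. We exclude quotient necks, through which the flow can be non-unique \cite{NQ}. Finally, we show that reducible models are $\kappa$-solutions, but we neither prove nor need this for irreducible ones.

\subsection{Notation and preliminaries}
Put $\square=\partial_t-\Delta$. With respect to a local orientation,
\[
\Rm=\begin{pmatrix}A_+&B\\B^t&A_-\end{pmatrix},\qquad\tr A_\pm=R/2,
\]
and $|\cdot|$ is the Hilbert--Schmidt norm. Hamilton's equations \cite{H86} are
\begin{gather*}
\square A_+=A_+^2+BB^t+2A_+^\#,\qquad\square A_-=A_-^2+B^tB+2A_-^\#,\\
\square B=A_+B+BA_-+2B^\#,\qquad\square R=\tfrac12R^2+2|B|^2.
\end{gather*}
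Let $\lambda$ be the least eigenvalue of $\Rm$. Let $x_\pm$ be the sum of the two least eigenvalues of $A_\pm$, and put $x=\min(x_+,x_-)$. Nonnegative isotropic curvature means $x\ge0$. On the bubble sheet with $R=2$, all three blocks are $\mathrm{diag}(0,0,1)$. In the barrier sense,
\begin{equation}\label{xeq}
\square x_\pm\ge x_\pm\left(R-\tfrac32x_\pm\right).
\end{equation}
We write $\dop=\square-2\ip{\nabla\log R}{\nabla\,\cdot}$, so that $R\,\dop(F/R)=\square F-F\,\square R/R$.

Pointed manifolds are $\eta$-close if they are $\eta$-close in $C^{[1/\eta]}$ on balls of radius $1/\eta$. We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item By Shi's estimates, the pasts with a given $C_0$ and $R(p)=1$ form a compact set under pointed smooth convergence (compare \cite[\S2]{KL17}). The points reached from any point of a past again form a past.
\item\label{F2} If a slice is complete with bounded curvature, then by \eqref{G} the flow is so for a definite time before and after it. Hence forward and backward uniqueness \cite{CZ2,Ko} apply.
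\item\label{F3} If $\Rm\ge0$, the image of $\Rm$ is the holonomy algebra, and it does not grow along backward paths \cite{H86}. If it is nonzero, it is $\mathfrak{so}(2)$, $\mathfrak{so}(2)^2$, $\mathfrak{so}(3)$, $\mathfrak u(2)$ or $\mathfrak{so}(4)$. We have $x>0$ exactly for $\mathfrak{so}(3)$ and $\mathfrak{so}(4)$.
\item\label{F4} If $q_i\to\infty$ in a slice of a model, then $r(q_i)/d(q_1,q_i)\to0$ by \eqref{Gamma}. So the rescaled limit at $q_i$ splits off a line \cite[Ch.~5]{MT}.
\end{enumerate}

\section{Control of the models}\label{sec:models}
Fix a function $\phi$ on $(-\infty,z_0]$, with $z_0>5$, such that $\phi=1$ for $z\le3$ and $\phi''<0$ on $(3,z_0)$, and such that $dz^2+\phi^2g_{S^q}$ closes up with constant curvature near $z_0$. For $q=2,3$, the Ricci flow of this metric times $\real^{3-q}$ is the \emph{standard solution} of type $q$. It has $\Rm\ge0$ and exists on an interval $[0,T_q)$, where $R\ge c/(T_q-t)$. Its pointed slices, normalized to $R=1$, are precompact, and their limits are complete, noncompact and simply connected. See \cite[\S2]{P2} and \cite[Appendix]{CZ1}.

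Let $\mathcal S$ be the set of normalized pointed slices of good models and standard solutions. A point is \emph{$\eta$-canonical} if its normalized pointed slice is $\eta$-close to a member of $\mathcal S$, or is a smooth limit of such slices. The main result of this section is the following.

\begin{proposition}\label{prop:rigid}
There are $\ep_0>0$ and $C_0$ such that \eqref{G} holds at every $\ep_0$-canonical point, and every past with $x\ge0$ whose points are all $\ep_0$-canonical is a good model.
\end{proposition}

After this section, \emph{canonical} means $\ep_0$-canonical.

\subsection{The sign of the curvature}
When $A_\pm\ge0$, let $u$ be the distance from $B$ to the convex set of off-diagonal blocks which make $\Rm$ nonnegative. This is a continuous function of $\Rm$. Cao and Xie \cite[(4.1)]{CX} prove a pointwise inequality: if $A_\pm\ge0$ on a backward neighborhood of a point with $u>0$, then in the barrier sense
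\begin{equation}\label{CX}
\square u\le\frac uR\,\square R-c\,\frac{u^3}R .
\end{equation}

\begin{lemma}\label{lem:sign}
Suppose $R>0$ and $x\ge0$ on a backward neighborhood of $p$. Then the least eigenvalue of $A_\pm/R$ has no negative minimum at $p$. If $A_\pm\ge0$ on the neighborhood, then $u/R$ has no positive maximum at $p$. Every past with $x\ge0$ has $\Rm\ge0$.
\end{lemma}
\begin{proof}
If $a_1\le a_2\le a_3$ are the eigenvalues of $A_\pm$, then $a_2\ge0$ and $\square a_1\ge a_1^2+2a_2a_3\ge0$. So $\dop(a_1/R)>0$ where $a_1<0$. The second statement follows from \eqref{CX}. For the third, the extreme values of $a_1/R$, and then of $u/R$, are attained on the compact set of pasts with $x\ge0$ and given $C_0$.
\end{proof}

\subsection{Volume and reducible models}
\begin{lemma}\label{lem:vol}
Given $C_0$, $\Gamma$ and $w>0$, there is a $C$ such that $\Vol B(p,\sigma)\ge w\sigma^4$ implies $R(p)\sigma^2\le C$ in any model with these constants.
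\end{lemma}
\begin{proof}
Otherwise some limit model has a slice with Euclidean volume growth. This property passes to limits at infinity. By \ref{F4} we can split off one line after another until the limit is flat, although $R=1$ at its base point.
\end{proof}

\begin{lemma}\label{lem:red}
A model whose final slice is locally a product is a $\kappa$-solution.
\end{lemma}
\begin{proof}
By \ref{F3} all slices are locally products. We claim that each has bounded curvature. Otherwise, blow up in a factor $N$ of its universal cover which has unbounded curvature. By \ref{F4}, $\dim N=3$ and the limit of $N$ is $\Sigma\times\real$. By \ref{F4} again, $\Sigma$ is compact. So $N$ has separating cross sections of arbitrarily small diameter near infinity. The Sharafutdinov retraction shows that this is impossible, as in \cite[Ch.~2]{MT}.

Let $(-T,0]$ be the maximal interval on which the final slice flows backward with bounded curvature on compact subintervals. Suppose $T<\infty$. The Harnack inequality \cite{H93} gives $R\le C/(T+t)$, so distances change by a bounded amount \cite[8.3]{P1}. Volume increases backward in time. Hence Lemma \ref{lem:vol} and \eqref{Gamma} bound $R$ along each worldline, and all worldlines reach one slice at time $-T$. That slice has bounded curvature, so \ref{F2} contradicts the choice of $T$. Thus $T=\infty$. The Harnack inequality bounds the curvature, and \eqref{G} gives noncollapsing.
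\end{proof}

\subsection{Reduced volume}
By \cite{MW}, a nonflat four-dimensional shrinking soliton with $\Rm\ge0$ is a finite quotient of $S^4$, $S^3\times\real$, $S^2\times\real^2$, $\mathbb{CP}^2$ or $S^2\times S^2$. The first three have density at least $2/e$. The other two, and all nontrivial quotients, have density less than $2/e$. We call these \emph{excluded}, and base them at a minimum of the potential.

\begin{lemma}\label{lem:shrinker}
The reduced volume based at a point of a model is nonincreasing. Let $V_\infty$ be its limit. Then the pasts of some sequence of points converge to a nonflat shrinking soliton of density at most $V_\infty$.
\end{lemma}
\begin{proof}
Let $\tau$ be backward time. Since $\sqrt R|\dot\gamma|\le R+|\dot\gamma|^2$, curves with bounded $\mathcal L$-length and bounded $\tau$ stay in some $P(p,D)$. So minimizers exist, and the reduced distance $\ell$ is proper on compact time intervals. The arguments of \cite[\S7]{P1} therefore apply. The weighted Jacobian $J_v(\tau)$ along each minimizer is nonincreasing, $\min\ell\le2$ at every time, and $V_\infty<1$.

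On minimizers to minimum points of $\ell$ we find points $q_k$, at times $\tau_k\to\infty$, with $\ell+\tau_kR\le C$. Rescale by $\tau_k$. The pasts of $q_k$ subconverge to a model or, if $\tau_kR\to0$, to Euclidean space. For $\tau>1$ the functions $\ell$ are locally bounded by concatenation, and then locally Lipschitz by the geodesic equation. So they subconverge. Put $U=(4\pi\tau)^{-2}e^{-\ell}$. For a test function $f$,
\[
\iint\left(\partial_\tau f+\ip{\nabla\ell}{\nabla f}\right)U=-\int\!\!\int f(\gamma_v(\tau))\,dJ_v(\tau)\,dv .
\]
The right side is at most $\sup|f|$ times the drop in reduced volume over the support of $f$, in absolute value, and this tends to zero. So the limit $U$ solves the conjugate heat equation. The equation $2\ell_\tau+|\nabla\ell|^2-R+\ell/\tau=0$ also passes to the limit, in the viscosity sense. Together they give $\tau(2\Delta\ell-|\nabla\ell|^2+R)+\ell=4$. By \cite[9.1]{P1} the limit is a shrinking soliton. Its density is $\int U\le V_\infty<1$, so it is not Euclidean.
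\end{proof}

\begin{lemma}\label{lem:univ}
All good models satisfy \eqref{G} and \eqref{Gamma} with the same $C_0$ and $\Gamma$. The set $\mathcal S$ is precompact, and its closure contains no excluded soliton.
\end{lemma}
\begin{proof}
Suppose $\Vol B(p,1)\ge w$. We claim that $R\le C(w)$ on a backward neighborhood of $p$ whose size depends only on $w$. This is \cite[11.6]{P1}, once we know that the flow exists far enough back. Let $(t_0,0]$ be an interval on which the worldline of $p$ exists and $\Vol B_t(p,1)\ge6^{-4}w$. By Lemma \ref{lem:vol} and \eqref{Gamma}, the union of these balls is relatively compact. The proof of \cite[11.6(a)]{P1} takes place in this union and gives $R\le C(w)(1+(t-t_0)^{-1})$ on $B_t(p,1/4)$. If $|t_0|\le\tau(w)$, distance distortion gives $B_0(p,1/5)\subset B_t(p,1/4)$. So the volume inequality stays strict, and we may take $t_0=-\tau(w)$.

Now let $\sigma$ be the radius at which the volume ratio about $p$ is half the Euclidean one. By the claim and volume comparison, the geometry of $B(p,D\sigma)$ at scale $\sigma$ is bounded in terms of $D$ alone. It remains to bound $R(p)\sigma^2$ from below. If this fails along a sequence, the limit at scale $\sigma$ is flat by the strong maximum principle. It is then static, so we can repeat the claim to extend it backward forever. It is not Euclidean, so it is collapsed at large scales. By \cite[7.3]{P1} the reduced volumes become arbitrarily small, a contradiction.

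Precompactness follows. An excluded soliton is compact or not simply connected, so it is not a limit of standard solutions. If it is a limit of slices of good models, then the limit model is the soliton flow, by \ref{F2}. Its reduced volume drops below $2/e$. But the reduced volume is upper semicontinuous under this convergence, because $J_v$ is dominated by a fixed Gaussian in $v$.
\end{proof}

\subsection{Completeness}\label{sec:complete}
\begin{lemma}\label{lem:horn}
Given $C_0$ and $\Gamma$, there is a $D_0$ such that a past with $\Rm\ge0$ which satisfies \eqref{G}, and satisfies \eqref{Gamma} for $D\le D_0$, is a model.
\end{lemma}
\begin{proof}
It suffices to show that the slices of all such pasts are complete. Compactness of this class then gives \eqref{Gamma} for all $D$, with a new $\Gamma$.

Suppose a slice is incomplete. Take a point and the largest radius within which its balls are relatively compact. There is a minimizing geodesic $\gamma$ of that length from the point which leaves every compact set. Parametrize it by the distance $s$ to the missing endpoint, and write $r(s)=r(\gamma(s))$. The closed balls about $\gamma(s)$ of radius less than $s$ are compact, and $r(s)\le s/D_0$. We consider only small $s$.

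\emph{Step 1: the local picture.} As $D_0\to\infty$, rescaled limits at points $\gamma(s)$ are models which contain a line. By Lemma \ref{lem:red} they have the form $N\times\real$, where $N$ is a three-dimensional $\kappa$-solution. So Lemma \ref{lem:harnack} gives, for large $D_0$,
\begin{equation}\label{har}
\left(\tfrac{d}{ds}R\right)^2\le2\left(\partial_tR+0.3R^2\right)\Rc(\gamma',\gamma').
\end{equation}
Call $s$ \emph{bad} if $\partial_tR\ge2.2R^2$ at $\gamma(s)$. A noncompact $N$ is the Bryant soliton or a quotient of the cylinder \cite{Br2}, and has $\partial_tR\le2R^2$ by Lemma \ref{lem:bry}. By compactness of $\kappa$-solutions, at bad parameters the limit $N$ is compact, with normalized diameter at most some $D_1$.

\emph{Step 2: away from bad parameters.} Let $s_2<s_1$ and $\Lambda=\log(s_1/s_2)$. Apply the second variation formula with the test function $\sqrt s$ on $[s_2,s_1]$, cut off linearly at $s_2/2$ and $2s_1$. This gives
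\[
\int_{s_2}^{s_1}s\Rc(\gamma',\gamma')\,ds\le\tfrac34\Lambda+C .
\]
By \eqref{har}, \eqref{G} and Cauchy--Schwarz, $|\log(r(s_1)/r(s_2))|\le C(1+\Lambda)$. If $(s_2,s_1)$ contains no bad parameter, then $(\frac d{ds}\log R)^2\le5\Rc(\gamma',\gamma')$ there. Since $\frac12\sqrt{15/4}<0.97$, we get
\begin{equation}\label{gain}
\frac{r(s_2)}{s_2}\ge c\,e^{0.03\Lambda}\,\frac{r(s_1)}{s_1}.
\end{equation}

\emph{Step 3: compact cross sections persist.} For each $\Lambda$ there is a $D_2$ such that, if $s$ is bad and $e^{-\Lambda}s\le s'\le s$, then the limit factor at $\gamma(s')$ has normalized diameter at most $D_2$. By iteration it suffices to take $s'\ge0.999s$ and to show that the diameters of the limit factors satisfy $\mathrm{diam}\,N'\le C\,\mathrm{diam}\,N$. The two scales are comparable by Step 2.

Let $a',a,b$ be the points of $\gamma$ at $1.02s$, $1.01s$, $0.99s$. Take $y$ with $d(a,y)=d(a,\gamma(s'))$ which converges to a point of $N'$, and put $l=d(y,\gamma(s'))$. Hinge comparison gives $d(a,y)+d(y,b)-d(a,b)\le Cl^2/s$. Hence $d(a',a)+d(a,y)-d(a',y)\le Cl^2/s$, and the angle at $a$ between $y$ and $b$ is at most $Cl/s$. Let $y_1$ be the point of the segment $[a,y]$ at distance $d(a,\gamma(s))$ from $a$. Toponogov's theorem gives $l/2\le d(y_1,\gamma(s))\le Cl$. So $y_1$ converges to a point of $N$ at distance at least $l/2$ from the base point. This proves the claim.

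\emph{Step 4: between bad parameters.} Fix $\Lambda\ge2$ and take $D_0$ large. Let $s_2<s_1$ be bad, and joined by a chain of bad parameters with logarithmic gaps at most $\Lambda$. By Step 3, almost product regions with compact cross sections cover $\gamma([s_2/4,s_1])$. They form a tube which can be left only through its ends. So there are minimizing geodesics in the tube from $\gamma(s_2/2)$ to all points of $B(\gamma(s_1),r(s_1))$. They pass within $CD_1r(s_2)$ of $\gamma(s_2)$. Comparing Jacobians along them in shells of widths $r(s_2)$ and $r(s_1)$, the Bishop--Gromov inequality gives
\begin{equation}\label{loss}
\frac{r(s_2)}{s_2}\ge c_1\frac{r(s_1)}{s_1},
\end{equation}
with $c_1>0$ independent of $\Lambda$.

\emph{Step 5: conclusion.} Choose $\Lambda$ so that the factor in \eqref{gain} is at least $2/c_1$. Since $r(s)/s$ is bounded, there are arbitrarily small bad parameters, and only finitely many gaps between them are longer than $\Lambda$. So the end of $\gamma$ lies in a single tube. Its cross sections have diameter at most $s/100$, and by \eqref{loss} the ratio $r(s)/s$ is bounded below at bad parameters.

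This is the situation of \cite[12.1]{P1}; see \cite[Ch.~10]{MT}. Adding one point to the tube gives a space of nonnegative Alexandrov curvature near that point. Blowing up along bad parameters gives a Ricci flow with $\Rm\ge0$ whose final slice is a nonflat piece of a metric cone. This contradicts Hamilton's strong maximum principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By Lemma \ref{lem:univ}, choose $C_0$ and $\Gamma$ so that \eqref{G} and \eqref{Gamma} hold on $\mathcal S$ with room to spare. Here $\partial_tR=\Delta R+2|\Rc|^2$ is determined by the slice. Take $D_0$ from Lemma \ref{lem:horn}. The excluded solitons satisfying \eqref{G} form a compact set. So we can choose $\ep_0$ such that $\ep_0$-canonical points satisfy \eqref{G}, satisfy \eqref{Gamma} for $D\le D_0$, and are never base points of excluded solitons. A past as in the statement is a model by Lemmas \ref{lem:sign} and \ref{lem:horn}. It is good by Lemma \ref{lem:shrinker}.
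\end{proof}

\section{Surgery}\label{sec:surgery}
Let $q\in\{2,3\}$. An \emph{$\ep$-cylinder of type $q$} is a chart $S^q\times\{y\in\real^{4-q}:|y|<1/\ep\}$ in which a multiple of $g$ is $\ep$-close to the unit cylinder. We work with this multiple. Put $L=1/(2\ep)$ and $z=L-|y|$. Use $z$ and $y/|y|\in S^{3-q}$ as coordinates, and let
\[
g_{cap}=dz^2+\phi(z)^2g_{S^q}+L^2g_{S^{3-q}},\qquad z\le z_0 .
\]
For $0\le z\le3$ this differs from $g$ by $O(\ep)$ in each fixed $C^m$.

Fix a cutoff $\chi$ with $\chi=1$ for $z\le1$ and $\chi=0$ for $z\ge2$. Fix a smooth function $w$ which vanishes for $z\le0$ and for $z\ge5$, with $w'=e^{kz-1/z}$ on $(0,4]$. Here $k\ge1+2\max_{[0,4]}|\phi'/\phi|$. The surgery replaces $\{z\ge0\}$ by the region $\{0\le z\le z_0\}$, with the metric
\[
\tilde g=e^{-2\sqrt\ep\,w}\left(\chi g+(1-\chi)g_{cap}\right).
\]
We call the new region the \emph{zone}. For $q=3$ this cuts a neck. For $q=2$ it replaces $S^2\times D^2$ by $D^3\times S^1$.

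For $0<\vartheta\le1/10$ define
\[
G=\max_{|\alpha_\pm|=1}\Big(\ip{A_+\alpha_+}{\alpha_+}+\ip{A_-\alpha_-}{\alpha_-}-2\vartheta\,|\ip{\alpha_+}{B\alpha_-}|\Big).
\]
Note that $R-x_+-x_--2\vartheta|B|\le G\le R-x_+-x_-$, and that $G=(1-\vartheta)R$ on the bubble sheet.

\begin{lemma}\label{lem:surgery}
For small $\ep$ the surgery decreases volume, and $R$ on the zone is comparable to its value on the chart. Moreover:
\begin{enumerate}[label=(\alph*)]
\item If $q=2$, then $x\ge c\sqrt\ep R$ on $\{z\ge1\}$. On $\{z\le1\}$, the ratios $x_\pm/R$ increase by at least $c\sqrt\ep\,w''$, and $G/R$ does not increase.
\item If $q=3$, then $x\ge cR$ and $A_\pm>0$ on the zone, and $\lambda\ge c\sqrt\ep R$ on $\{z\ge1\}$. On $\{z\le1\}$, the ratio $\lambda/R$ increases by at least $c\sqrt\ep\,w''$, and $u/R$ does not increase.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statements are clear. On $\{z\le1\}$ put $\varsigma=\sqrt\ep\,w''$. Since $w'\le w''$, the formula for a conformal change gives, in orthonormal frames,
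\[
e^{-2\sqrt\ep\,w}\,\widetilde\Rm=\Rm+\varsigma\,(E+o(1))\qquad\text{as }\ep\to0 .
\]
Here $E$ is twice the projection onto $\partial_z\wedge\partial_z^\perp$. Its diagonal blocks are the identity, its off-diagonal block is orthogonal, and its scalar curvature is $6$. So $x_\pm$ increases by $(2+o(1))\varsigma$, $R$ by $(6+o(1))\varsigma$, and $G$ by at most $(2+2\vartheta+o(1))\varsigma$. This gives the claims in (a) for $z\le1$.

Let $q=3$, and let $S$ be any symmetric operator near the curvature operator of the neck. The least eigenvector of $S+\varsigma(E+o(1))$ is nearly in $\partial_z\wedge\partial_z^\perp$. So its least eigenvalue exceeds that of $S$ by at least $\varsigma$. Taking $S=\Rm$ gives the claim for $\lambda$. Taking for $S$ the nearest nonnegative operator with the same diagonal blocks gives the claim for $u$.

The metric $g_{cap}$ has $\Rm\ge0$. On $\{1\le z\le4\}$ the interpolation costs $O(\ep)$. The conformal factor adds at least $c\sqrt\ep$ to $x$ if $q=2$, and to the radial sectional curvatures if $q=3$. This is because $w''+2w'\phi'/\phi\ge w'$. On $\{z\ge4\}$, the metric $g_{cap}$ already has $x\ge c$ if $q=2$, and $\lambda\ge c$ if $q=3$.
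\end{proof}

\begin{definition}\label{def:flow}
Let $h/h'\ge10$ be an integer. A \emph{flow with surgery} with parameters $(\ep,h,h',H)$ evolves by Ricci flow, apart from the following operations.
\begin{itemize}
\item At each positive multiple of $h^2/10$, choose a maximal disjoint family of $\ep$-cylinders of type $2$ with $1\le Rh^2\le2$ at their centers, and do surgery on each.
\item At each positive multiple of $h'^2/10$, do the same with type $3$ and $1\le Rh'^2\le2$.
\item Whenever $R$ reaches $H$ on a component, discard that component.
\end{itemize}
\end{definition}

Fix $C_s\ge3$ so that $C_s^{-1}<Rh^2<C_s$ on zones and charts of type $2$, and likewise with $h'$ for type $3$. We always take $H>C_sh'^{-2}$. A bounded time interval contains only finitely many operations. The slices just before and just after a surgery both count as part of the flow.

\section{Control of flows with surgery}\label{sec:control}
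In a flow with surgery, a backward path must stop when it meets a zone in a post-surgery slice. In this section a past whose points are all canonical also counts as a flow with surgery, in which no surgeries occur.

\begin{definition}
A point $p$ with $R(p)>0$ is \emph{$(D,\delta)$-admissible} if $P(p,D)$ does not reach the initial time, and all points with $t\le t(p)$ and $|\Rm|\ge R(p)/D$ satisfy $x\ge-\delta R$ and are canonical. If $p$ lies in a post-surgery slice, the points at that stage are not required to be canonical.
\end{definition}

A sequence $p_i$ is \emph{admissible} if this holds with $D_i\to\infty$ and $\delta_i\to0$. We always rescale so that $R(p_i)$ is a fixed constant and $t(p_i)=0$. The sequence is \emph{surgery-free} if, for each $D$, the sets $P(p_i,D)$ eventually meet no zone. By Proposition \ref{prop:rigid}, an admissible surgery-free sequence subconverges to a good model.

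\subsection{Canonical neighborhoods}
\begin{lemma}\label{lem:can}
There are $\ep$, $D$ and $\delta$ such that every $(D,\delta)$-admissible point is $\ep_0/2$-canonical.
\end{lemma}
\begin{proof}
Take an admissible sequence of counterexamples with $\ep_i\to0$. It has no surgery-free subsequence. So there are backward paths of bounded length from $p_i$ to a zone. The post-surgery slices, based at the endpoints of these paths, converge to the initial slice of a standard solution.

We follow the flows forward from there, as in \cite[4.5]{P2}. Suppose they converge to the standard solution up to some time $t<T_q$. By \eqref{G}, the curvature stays bounded on all bounded regions for a definite further time. No new surgery touches such a region, since a slice of the limit would then be a cylinder, and these slices are diffeomorphic to $\real^4$. The component is not discarded before time $t(p_i)$, since it contains points of the path. By uniqueness, the convergence continues.

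Since $R\ge c/(T_q-t)$, the reversed paths stay in a compact part of the standard solution. So $p_i$ converges to a point of it, a contradiction.
\end{proof}

From now on $\ep$ is fixed. We will increase $D$ and decrease $\delta$.

\subsection{Points with small isotropic curvature}
\begin{lemma}\label{lem:deg}
Let $p_i$ be admissible, with $x/R\to0$ at $p_i$. After passing to a subsequence, there is a surgery-free sequence $p_i'$, on the same worldlines at times $-o(1)$, which converges to the shrinking bubble sheet. Either $p_i'=p_i$, or $p_i'$ lies just before a surgery, at a point where $z\le o(1)$ or outside all charts. In the second case, no other surgery occurs within bounded distance before time $0$. In particular, $\Rm/R$ at $p_i$ converges to its value on the bubble sheet.
\end{lemma}
\begin{proof}
Zones at bounded distance have scale comparable to $r(p_i)$, so the times at which they occur are separated by a definite amount. If one occurs at a time $-o(1)$, let $p_i'$ be the point of the worldline just before that surgery. Otherwise let $p_i'=p_i$. By Lemma \ref{lem:surgery}, $p_i'$ exists, has $z\le o(1)$ if it lies in a chart, and has $x/R\to0$.

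Suppose $p_i'$ is not surgery-free. Pass to a subsequence, and let $D^*$ be the limit of the lengths of shortest backward paths to a zone. The limit of $P(p_i',D^*)$ is a smooth flow with $x\ge0$ and $x=0$ at the base point. By \eqref{xeq} and the strong maximum principle, $x$ vanishes on all of it. The zone occurs at a time $t^*<0$. Take a ball about the point where it is reached, large enough to meet $\{z\ge1\}$. The limit flow exists on this ball for a definite time after $t^*$. By Lemma \ref{lem:surgery} and the strong maximum principle, $x>0$ there for $t>t^*$. But $P(p_i',D^*)$ contains such points: push the last part of the path slightly forward in time. This is a contradiction.

So the limit is a good model with $x\equiv0$. By Lemma \ref{lem:shrinker} it contains points $q_k$ whose slices converge to the bubble sheet. We claim that for large $k$ their holonomy is not $\mathfrak u(2)$. Otherwise the almost product region about $q_k$ is K\"ahler, with positive bisectional curvature, and its complex structure is close to a product one. Since $H^1(\mathbb{CP}^1,\mathcal O)=H^1(\mathbb{CP}^1,\mathcal O(2))=0$, a fiber can be perturbed to a holomorphic sphere with normal bundle of degree zero. But this normal bundle is a quotient of a positive bundle, so its degree is positive.

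By \ref{F3} and Lemma \ref{lem:red}, the past of $q_k$ is a $\kappa$-solution covered by a product of two surfaces. Each factor is a round sphere or a plane \cite[11.3]{P1}. Being good, it is the bubble sheet. By \ref{F2}, so is the whole model.
\end{proof}

\begin{lemma}\label{lem:level}
There are $\theta,\delta>0$ and $D$ such that $x\ge\theta R$ at every $(D,\delta)$-admissible point with $R=C_sh^{-2}$.
\end{lemma}
\begin{proof}
Otherwise Lemma \ref{lem:deg} gives a surgery-free sequence which converges to the shrinking bubble sheet. Backward along the base worldline, $R^{-1}$ increases at unit rate from at most $h^2/3$. So at some multiple of $h^2/10$ the worldline is the center of an $\ep$-cylinder with $1<Rh^2<2$. By maximality, one of the chosen charts meets this one. Then there is a zone at bounded distance, a contradiction.
\end{proof}

\subsection{The pinching estimate}\label{sec:pinch}
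Define a concave increasing function by $\varphi(Y)=\sqrt{Y+2}$ for $Y\ge-1$ and $\varphi(Y)=(Y+3)/2$ for $Y\le-1$. Put
\[
X_\pm=\frac{x_\pm}{\delta R},\qquad J=\frac GR-(1-\vartheta)(1+2\delta).
\]
The two conditions that we preserve are
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $X_++\varphi(X_-)\ge0$ and $X_-+\varphi(X_+)\ge0$;
\item\label{P2} $J\le\vartheta\delta/10$.
\end{enumerate}
Condition \ref{P1} follows from $x\ge-\delta R$, and it implies $x\ge-\sqrt\delta R$ for small $\delta$. Since $\varphi(Y)\le(Y+3)/2$, it also implies
\begin{equation}\label{lin}
2X_\pm+X_\mp\ge-3,\qquad X_++X_-\ge-2 .
\end{equation}
We choose $\vartheta$ small, with $x>\vartheta R$ on zones of type $3$ and on the part $\{z\ge1\}$ of zones of type $2$. By Lemma \ref{lem:surgery}, surgery then preserves \ref{P1} and \ref{P2}, and also their strict versions.

\begin{lemma}\label{lem:P2}
Let $\vartheta$ be small, and then $\delta$ small and $D$ large. At a $(D,\sqrt\delta)$-admissible point where \ref{P1} holds and $J\ge\vartheta\delta/20$, we have $\dop J<0$ in the barrier sense.
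\end{lemma}
\begin{proof}
Scale so that $R=2$. Let $\alpha_\pm$ attain the maximum in $G$, with $b=\ip{\alpha_+}{B\alpha_-}\ge0$. Put $\xi_\pm=1-\ip{A_\pm\alpha_\pm}{\alpha_\pm}\ge x_\pm$, $s=\xi_++\xi_-$ and $\kappa=1-b$. Since $J>0$, we have $s\le2\vartheta$. By Lemma \ref{lem:deg}, $\Rm$ is as close as we like to that of the bubble sheet. So $\kappa$ and $\xi_\pm$ are small.

Write $B\alpha_-=b\alpha_++n_+$ and $B^t\alpha_+=b\alpha_-+n_-$. Let $A_\pm'$ and $B'$ be the blocks orthogonal to $\alpha_\pm$. Maximality gives $A_\pm\alpha_\pm=(1-\xi_\pm)\alpha_\pm+\vartheta n_\pm$. Extending $\alpha_\pm$ by parallel transport gives a lower barrier for $G$. Using $2\det A_\pm'\le\xi_\pm^2/2$ and $2|\det B'|\le|B'|^2$, we find
\[
\square G\le2-2s+\tfrac32(\xi_+^2+\xi_-^2)+2b^2-2\vartheta(2-s)b+|n_+|^2+|n_-|^2+2\vartheta|B'|^2 .
\]
Subtract $G\,\square R/R=(2-s-2\vartheta b)(1+|B|^2)$. The terms in $n_\pm$ and $B'$ have a favorable sign, and we obtain
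\[
2\dop J\le-2bF+2\vartheta b\kappa^2-(1+b)s\kappa+\tfrac32(\xi_+^2+\xi_-^2),\qquad F:=\vartheta(2\kappa-s).
\]
By \eqref{lin}, $\sigma:=s+4\delta\ge0$ and $|\xi_\pm|\le2\sigma+2\delta$. The definition of $J$ gives $F=2J+(1-\vartheta)\sigma$. Hence $\sigma$, $\vartheta\delta$ and $\vartheta|\kappa|$ are all at most $CF$. So the last three terms are at most $C(|\kappa|+\sigma+\delta/\vartheta)F$, which is less than $F$.
\end{proof}

Near the bubble sheet, the largest eigenvalue $a_\pm$ of $A_\pm$ is simple. Let $\omega_\pm$ be unit eigenvectors with $\ip{\omega_+}{B\omega_-}>0$, and put
\[
e_+=|\nabla\omega_+|^2+|B|^2-|B^t\omega_+|^2,\qquad e_-=|\nabla\omega_-|^2+|B|^2-|B\omega_-|^2 .
\]
Differentiating $x_\pm=\tr A_\pm-a_\pm$ gives, when $R$ is comparable to $1$,
\begin{equation}\label{xeq2}
R\,\dop(x_\pm/R)\ge c\,e_\pm+x_\pm\left(2a_\pm-\square R/R\right).
\end{equation}
The last bracket vanishes on the bubble sheet. The next lemma says that $e_\pm$ control the average of $x_+-x_-$.

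\begin{lemma}\label{lem:euler}
Let $g$ be a metric on $S^2\times B_2$ which is sufficiently close to the bubble sheet in $C^{10}$. There is a measure $m\le C\Vol$ of mass at least $1/C$ such that
\[
\left|\int(x_+-x_-)\,dm\right|\le C\int(e_++e_-)\,dm .
\]
\end{lemma}
\begin{proof}
The $2$-vector $\omega_++\omega_-$ spans a plane field $V$. This is the graph of a small $\real^2$-valued $1$-form $v(\cdot,y)$ on $S^2$, depending on $y\in B_2$. For $|c|\le1$, the implicit function theorem gives $f_c:S^2\to\real^2$ with mean $c$ such that $\tau=df_c-v(\cdot,f_c)$ is coclosed. The graphs $\Sigma_c$ are the leaves of a foliation close to the product one.

Up to an error $o(1)|\tau|$, the form $d\tau$ is the integrability tensor of $V$, which is bounded by $C(|\nabla\omega_+|+|\nabla\omega_-|)$. As $H^1(S^2)=0$, it follows that
\[
\int_{\Sigma_c}|\tau|^2\le C\int_{\Sigma_c}(e_++e_-).
\]
The plane bundle $\omega_\pm^\perp\subset\Lambda^2_\pm$ has curvature $\Rm(\omega_\pm)+O(|\nabla\omega_\pm|^2)$, up to a universal factor. The integrals of these two forms over $\Sigma_c$ lie in a fixed discrete set and are close to their common value on the bubble sheet. So they are equal. With $b=\ip{\omega_+}{B\omega_-}$,
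\[
\Rm(\omega_+)-\Rm(\omega_-)=(a_+-b)\omega_+-(a_--b)\omega_-+n,
\]
where $n\perp\omega_\pm$ and $|n|^2\le e_++e_-$. The tangent plane of $\Sigma_c$ makes an angle $O(|\tau|)$ with $V$. So this form restricts to the area form times $(a_+-a_-)/\sqrt2+O(|\tau|^2+|n|^2)$. Finally $a_+-a_-=x_--x_+$. Integrate over $\Sigma_c$ and then over $c$.
\end{proof}

\begin{lemma}\label{lem:P1}
With $\vartheta$ fixed, let $\delta$ be small and $D$ large. Suppose $p$ is $(D,\sqrt\delta)$-admissible, and that \ref{P1} and \ref{P2} hold at all points with $t\le t(p)$ and $|\Rm|\ge R(p)/D$. Then \ref{P1} is strict at $p$.
\end{lemma}
\begin{proof}
Surgery preserves the strict inequalities, so we may assume that $p$ has a smooth backward neighborhood. Suppose $X_++\varphi(X_-)=0$ at $p$. The other inequality in \ref{P1} forces $X_-\ge-1$. So $X_+=-\mu$ and $X_-=\mu^2-2$ for some $\mu\ge1$. Put
\[
U=\frac{X_+}\mu,\qquad V=\frac{X_-+2}{\mu^2},\qquad Z=U+\tfrac12V+\tfrac12 .
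\]
By concavity of $\varphi$, we have $Z\ge0$ wherever \ref{P1} holds. Also $Z(p)=0$.

\emph{Case 1: $\mu^2\le1+\vartheta/100$.} Then $|X_\pm+1|\le\vartheta/100$ at $p$. From \ref{P2} and the lower bound for $G$,
\[
\vartheta(R-2|B|)\le x_++x_-+2\delta R-1.9\,\vartheta\delta R\le-1.8\,\vartheta\delta R .
\]
Since $\square R/R\ge2|B|$ and $x_\pm<0$, inequality \eqref{xeq} gives
\[
R\,\dop(x_\pm/R)\ge x_\pm\left(R-2|B|-\tfrac32x_\pm\right)>0 .
\]
So $\dop Z>0$ at a minimum of $Z$, which is impossible.

\emph{Case 2: $\mu^2\ge1+\vartheta/100$.} Take a sequence of such points $p_i$ with $\delta\to0$ and $D\to\infty$. The tangent lines to $\varphi$ give
\[
Z+\tfrac12(\nu-1)(V-1/\nu)\ge0\qquad\text{for }0<\nu\le\mu .
\]
Taking $\nu$ slightly above and slightly below $1$, we get for each $\eta>0$
\[
|U+1|+|V-1|\le\eta+C_\eta Z .
\]
At $(U,V)=(-1,1)$, the quantity $(X_--X_+)/\mu^2$ equals $(1-1/\mu)(1+2/\mu)$, which is bounded below. Therefore
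\begin{equation}\label{diff}
x_--x_+\ge\delta\mu^2R\,(c-CZ).
\end{equation}

Let $p_i'$ be given by Lemma \ref{lem:deg}. On a fixed backward neighborhood $S^2\times B_3\times[-3,0]$ of $p_i'$, inequality \eqref{xeq2} gives
\[
\dop Z\ge c\,\frac{e_++e_-}{\delta\mu^2}-o(1)(1+Z).
\]
We claim that
\begin{equation}\label{small}
\int_{-2}^{-1}\int_{S^2\times B_2}\left(Z+\frac{e_++e_-}{\delta\mu^2}\right)\longrightarrow0 .
\end{equation}
The operators $\dop$ converge smoothly, so their Dirichlet Green's functions are bounded below in the interior. If \eqref{small} failed, we would thus have $Z\ge c>0$ on a ball of small fixed radius about $p_i'$. A surgery at that time does not decrease $Z$ on this ball. During the remaining time $o(1)$ we have $Z\ge0$ and $\dop Z\ge-C(1+Z)$, by \eqref{xeq}. The maximum principle then gives $Z(p_i)>0$, which is false.

Now integrate \eqref{diff} against the measures of Lemma \ref{lem:euler} for $t\in[-2,-1]$. By \eqref{small} the result is at least $c\,\delta\mu^2$. By Lemma \ref{lem:euler} and \eqref{small} it is $o(\delta\mu^2)$. This is a contradiction.
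\end{proof}

\begin{lemma}\label{lem:gap}
There is a $\delta_0>0$ such that a past which has canonical points and satisfies \ref{P1} for some $\delta\le\delta_0$ is a good model. On good models, $J\le\vartheta\delta/20$ for all $\delta\le\delta_0$.
\end{lemma}
\begin{proof}
Consider the compact set of all pointed limits of the given past. Condition \ref{P1} becomes weaker as $\delta$ increases. Let $\delta$ be the infimum of the values for which it holds on this set. Suppose $\delta>0$. Then equality occurs at some point. Lemma \ref{lem:P2}, applied at a maximum of $J$, gives \ref{P2}. This contradicts Lemma \ref{lem:P1}. So $x\ge0$, and Proposition \ref{prop:rigid} applies. The last statement also follows from Lemma \ref{lem:P2} at a maximum of $J$.
\end{proof}

We now fix $\vartheta$, $\delta\le\delta_0$ and $D$ so that Lemmas \ref{lem:can}, \ref{lem:level}, \ref{lem:P2} and \ref{lem:P1} all apply to $(D,\sqrt\delta)$-admissible points.

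\section{Full flows}\label{sec:full}
Call a point \emph{controlled} if it is canonical and satisfies \ref{P1} and \ref{P2}. Call it \emph{strictly controlled} if it is $\ep_0/2$-canonical and the inequalities are strict.

\subsection{Existence for a uniform time}
\begin{lemma}\label{lem:exist}
In the setting of Theorem \ref{thm:main} there are $K$ and $T'>T$ with the following property. For all small $h$, and all $h'$ and $H$, the flow with surgery from $g(0)$ exists on $[0,T']$, and all its points with $|\Rm|\ge K$ are controlled. In the setting of Theorem \ref{thm:thin} the same holds with $K=0$ and any $T'$.
\end{lemma}
\begin{proof}
Consider Theorem \ref{thm:main}. By its hypothesis and Lemma \ref{lem:gap}, we can choose $K>4\max|\Rm_{g(0)}|$ so that all points of the smooth flow with $|\Rm|\ge K/4$ are $\ep_0/4$-canonical and have $x\ge-\delta R/2$ and $J\le\vartheta\delta/15$. Let $T'=T+T_0$, with $T_0$ to be chosen. Take $h$ so small that nothing is modified before time $T-T_0$.

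Let $t_*\le T'$ be the supremum of the times up to which the conclusion holds. Until then $|\Rm|\le\max(K,2H)$, so the flow reaches $t_*$. It suffices to show that all points at time $t_*$ with $|\Rm|\ge K/2$ are strictly controlled, both before and after any surgery. By \eqref{G} there is a $K'$, independent of $T_0$ and $h$, such that points with $|\Rm|\ge K'$ are $(D,\sqrt\delta)$-admissible.

First let $K/2\le|\Rm|(p)\le K'$. By \eqref{G}, the curvature is bounded on a backward neighborhood of $p$ of definite size. For small $h$ no surgery touches it. For small $T_0$, the worldline of $p$ therefore has $|\Rm|\ge K/4$ at time $T-T_0$. So at that time the ball of radius $4r/\ep_0$ about it has bounded geometry. By \eqref{G} and Shi's estimates, the metric on a slightly smaller ball changes by $O(T_0)$ in each $C^m$ up to time $t_*$. Hence $p$ is strictly controlled.

Now let $|\Rm|(p)\ge K'$. Then $p$ is $\ep_0/2$-canonical by Lemma \ref{lem:can}. Before surgery, \ref{P2} is strict by Lemma \ref{lem:P2}, and \ref{P1} is strict by Lemma \ref{lem:P1}. Surgery preserves both.

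For Theorem \ref{thm:thin}, the last paragraph covers all points for which $P(p,D)$ does not reach the initial time. For the others, use the proof of Lemma \ref{lem:can}, with the shrinking bubble sheet in place of the standard solution. If $h$ is small, no surgery interferes. So these points are as close to the bubble sheet as we like when $\ep_*$ is small, and they are strictly controlled.
\end{proof}

\subsection{The discarded components}
It remains to show that we discard only components of high curvature. Fix a small $h$.

\begin{lemma}\label{lem:pic}
There is a $\theta'>0$ such that $x\ge\theta'R$ wherever $R\ge C_sh^{-2}$.
\end{lemma}
\begin{proof}
Hamilton \cite[\S2.1]{H97} constructs closed convex cones, invariant under the curvature ODE, on each of which $x\ge\theta'R$ for some $\theta'>0$. Every compact set of operators with $x>0$ lies in one of them. By Lemmas \ref{lem:level} and \ref{lem:surgery}, one cone contains the curvature of $\{R=C_sh^{-2}\}$ and of all zones of type $3$. Zones of type $2$ do not meet $\{R\ge C_sh^{-2}\}$. Apply the maximum principle on that set.
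\end{proof}

\begin{lemma}\label{lem:pos}
There is a $\theta''>0$ such that, for all small $h'$ and all $H$, we have $\lambda\ge\theta''R$ wherever $R=C_sh'^{-2}$.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples $p_i$, with $h_i'\to0$ and $\limsup\lambda/R\le0$.

We first claim that $\liminf\lambda/R\ge0$ along every sequence of points of these flows with $R\to\infty$. Such sequences are admissible by Lemma \ref{lem:pic}, and only zones of type $3$ lie at bounded distance. Among them, choose one which makes the limit of the least eigenvalue of $A_\pm/R$ as small as possible. Suppose this limit is negative. If there is a nearby zone at time $-o(1)$, move the points back to just before that surgery. They do not lie in the zone, since $A_\pm>0$ there. Now they have smooth backward neighborhoods of definite size, and the limit contradicts Lemma \ref{lem:sign}. So $A_\pm\ge0$ in all limits. Repeat the argument for the largest limit of $u/R$, defined using the positive parts of $A_\pm$. We can again move back across a surgery, because $u=0$ on $\{z\ge1\}$ and $u/R$ does not increase on $\{z\le1\}$. This proves the claim.

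Now repeat the first two paragraphs of the proof of Lemma \ref{lem:deg} with $\lambda$ in place of $x$, using Lemma \ref{lem:surgery}(b) and \ref{F3}. We obtain a surgery-free sequence whose limit is a good model with $\lambda\equiv0$ and $x\ge\theta'R$. By \ref{F3} and Lemma \ref{lem:red} it is covered by $N\times\real$, where $N$ is a $\kappa$-solution with pinched Ricci curvature. So $N$ is round, and the model, being good, is $S^3\times\real$. As in Lemma \ref{lem:level}, this contradicts the maximality of the families of type $3$.
\end{proof}

Fix such an $h'$. There are no zones in $\{R\ge C_sh'^{-2}\}$. On the boundary of this set the curvature lies in a compact set of positive operators, and hence in a pinching set \cite{H86}. By the maximum principle, it lies in the pinching set throughout. So as $H\to\infty$, rescaled limits at points with $R=H$ have pointwise constant sectional curvature. By Schur's lemma they are spherical space forms. We choose $H$ so large that $R\ge H/2$ on every discarded component.

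\subsection{Convergence}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:thin}]
Let $h\to0$, with $h'$ and $H$ chosen as above. All modifications take place where $R\ge h^{-2}/C_s$. So $R$ has a uniform lower bound, and by Lemma \ref{lem:surgery} the volume has a uniform upper bound on $[0,T']$.

Fix $\Lambda$. By Lemma \ref{lem:exist}, \eqref{G} and Shi's estimates, each point with $R\le\Lambda$ has a neighborhood in spacetime, of definite size, on which the geometry is bounded. For small $h$ it is untouched by the modifications. The injectivity radius there is bounded below, by \eqref{G} where $|\Rm|\ge K$, and elsewhere by following the worldline back to time $T-T_0$. Hence a bounded number of these neighborhoods cover $\{R\le\Lambda\}$. A diagonal argument, as in \cite{KL17}, gives a limit spacetime on $[0,T']$ on which $R$ is bounded below and proper.

Points of the limit with $|\Rm|>K$ are controlled. So along sequences with $R\to\infty$, the rescaled limits are pasts which have canonical points and satisfy \ref{P1}. By Lemma \ref{lem:gap} they are good models. Thus the limit is a singular Ricci flow.

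In Theorem \ref{thm:main}, no modification occurs before a given time $t<T$ once $h$ is small. So the limit equals $g(t)$ for $t<T$. In Theorem \ref{thm:thin}, $R$ is proper and $\square R\ge R^2/2$. So the limit is empty after time $2/\min R_{g_0}$, and we take $T'$ larger than this.
\end{proof}

\section{Type I singularities}\label{sec:typeI}
We now check that the flows in Theorem \ref{thm:typeI} satisfy the hypothesis of Theorem \ref{thm:main}. Assume that $M$ is connected. If a tangent flow is $S^4$, then $g(t)$ becomes round \cite{H86} and there is nothing to prove.

Consider ancient flows which are complete, with bounded curvature on compact time intervals. Such a flow is \emph{asymptotically cylindrical} if $|t|^{-1}g(t)$, based at a fixed point, converges to a round cylinder as $t\to-\infty$. We use the following results of Bamler and Lai \cite[Theorems 1.3, 1.5 and 1.8]{BL}.
\begin{enumerate}[label=(BL\arabic*)]
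\item\label{BL1} There is an $\eta>0$ with the following property. If, at some fixed point, $|t|^{-1}g(t)$ is $2\eta$-close to the time $-1$ slice of a shrinking cylinder for all $t<0$, then the flow is that shrinking cylinder.
\item\label{BL2} An asymptotically cylindrical flow has a vector-valued invariant $Q$, which scales like a length. Among noncollapsed limits of closed flows, $Q$ is continuous under pointed smooth convergence to a flow asymptotic to the same cylinder.
\item\label{BL3} If $Q=0$, then either the flow is a shrinking cylinder, or at all times it is exponentially close to a Bryant soliton times a Euclidean factor, far from the tip.
\end{enumerate}

Shift time so that $T=0$. Let $\mathcal A$ be the set of asymptotically cylindrical flows on $t<0$ which are limits of blow-ups of $g$ about points $(p_i,0)$. They satisfy $|\Rm|\le C/|t|$. The second alternative in \ref{BL3} violates this bound. So members of $\mathcal A$ with $Q=0$ are shrinking cylinders.

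Call a time $t$ \emph{cylindrical} for a worldline if $|t|^{-1}g(t)$ is $\eta$-close there to the time $-1$ slice of a given shrinking cylinder. We use the following observation, for $g$ and for members of $\mathcal A$. Let $s_i\le t_i<0$ and $\Lambda_i\to\infty$. Suppose that all times in $[\Lambda_is_i,s_i)$ are cylindrical for $p_i$, and that either $s_i=t_i$ or $s_i$ is not cylindrical. Rescale by $|s_i|$. By \ref{BL1}, applied to its blow-downs, any limit lies in $\mathcal A$.

\smallskip
\noindent$(*)$ \emph{If this limit is a shrinking cylinder, then so is the limit at $(p_i,t_i)$ rescaled by curvature.}
\smallskip

This is clear if $s_i=t_i$. Otherwise the limit cylinder is not singular at time $0$, because $s_i$ is not cylindrical. Pseudolocality \cite[10.3]{P1} then extends the smooth convergence up to time $0$, and this covers $t_i$.

\begin{lemma}\label{lem:A}
Every member of $\mathcal A$ is a shrinking cylinder.
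\end{lemma}
\begin{proof}
By the curvature bound, distances between worldlines are $O(\sqrt{|t|})$. So all sufficiently negative times are cylindrical for any given worldline. Let $(p_i,t_i)$ be any points with $t_i\to-\infty$. Let $s_i$ be the first time which is not cylindrical for $p_i$, or $t_i$ if that is earlier. By \ref{BL2}, the limit at scale $\sqrt{|s_i|}$ has $Q=0$, so it is a cylinder.

By $(*)$, at early times every point is arbitrarily close to a cylinder. So at early times all points are canonical and $x\ge-\delta_0R$. Lemma \ref{lem:gap} gives $\Rm\ge0$ there, and hence at all times. A noncollapsed Type I ancient flow with $\Rm\ge0$ is locally symmetric \cite{LR}. Being asymptotically cylindrical, it is a shrinking cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typeI}]
Suppose $|\Rm|(p_i,t_i)\to\infty$ and $p_i\to p$. Then $p$ is a singular point, and all blow-up limits about $(p,0)$ are nonflat tangent flows \cite{EMT}. They form a connected set, so they are all the same cylinder. Hence there is a $t_1<0$ such that all times in $[t_1,0)$ are cylindrical for $p$, with room to spare.

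Let $s_i$ be the first time after $t_1$ which is not cylindrical for $p_i$, or $t_i$ if that is earlier. Then $s_i\to0$. By Lemma \ref{lem:A} and $(*)$, the limit at $(p_i,t_i)$ is a shrinking cylinder, which is a good model. Now apply Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{A local Harnack inequality}
The point of the next lemma is that the error does not depend on $V$. The proof localizes Hamilton's argument \cite{H93}.

\begin{lemma}\label{lem:harnack}
Suppose that pointed Ricci flows with $\Rm\ge0$, not necessarily complete, converge smoothly to a complete ancient flow with bounded curvature. Given $\eta_0>0$, all but finitely many of them satisfy, at the base point and for every vector $V$,
\[
\partial_tR+\eta_0+2\ip{\nabla R}V+2\Rc(V,V)\ge0 .
\]
\end{lemma}
\begin{proof}
Work on $[-T,0]$, with $T$ large. Let $\eta$ be small. The limit carries a compactly supported cutoff $\chi\in[0,1]$, equal to $1$ at the base point, with $|\nabla\chi|+|\square\chi|<\eta^2$. Transplant it to the approximating flows. Near its support, their curvature and its first derivatives of orders up to $4$ are bounded, independently of $T$ and $\eta$. On $\{\chi>0,\ t>-T\}$ put
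\[
\psi=\frac1{t+T}+\frac\eta{\chi^2}.
\]
Then $\square\psi\ge-\psi^2$ and $|\nabla\log\psi|^2\le4\eta^3\psi$.

Let $Z(U,W)$ be Hamilton's Harnack quadratic in a $2$-form $U$ and a vector $W$, with the coefficient $1/2t$ of $\Rc(W,W)$ replaced by $\psi$. For small $\varsigma>0$ put
\[
\hat Z=Z+\alpha|W|^2+\beta|U|^2,\qquad\alpha=e^{K(t+T)}(\eta^2+\sqrt\varsigma\,\psi),\qquad\beta=\varsigma e^{K(t+T)}.
\]
Since $\alpha\to\infty$ at the parabolic boundary, $\hat Z$ is positive definite near it.

Suppose $\hat Z$ acquires a first null vector $(U,W)$. Choose the origin of time in \cite[Theorem 4.1]{H93} so that $1/2t=\psi$ at that point, and extend $U$ and $W$ as prescribed there. In particular $\nabla W=0$, $\square W=2\psi W$, $\square U=0$ and $|\nabla U|\le C(1+\psi)|W|$. The reaction terms in that theorem are nonnegative when evaluated on $\hat Z\ge0$. Estimating their difference from the true ones, as in \cite[\S5]{H93}, we get
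\begin{align*}
\square\hat Z\ge{}&\left(\square\alpha+4\psi\alpha-C\alpha-C\beta(1+\psi)^2\right)|W|^2+(K-C)\beta|U|^2\\
&+(\square\psi+2\psi^2)\Rc(W,W)-2(\nabla_{\nabla\psi}\Rc)(W,W).
\end{align*}
The second line comes from the difference between $\psi$ and $1/2t$. Since $\Rc\ge0$ has bounded second derivatives, $|(\nabla\Rc)(W,W)|^2\le C\Rc(W,W)|W|^2$. So the second line is at least $-C|\nabla\log\psi|^2|W|^2\ge-C\eta^3\psi|W|^2$. On the other hand,
\[
\square\alpha+4\psi\alpha\ge K\alpha+e^{K(t+T)}\left(4\eta^2\psi+3\sqrt\varsigma\,\psi^2\right).
\]
Take $K$ large, independently of $T$ and $\eta$, and then $\eta$ and $\varsigma$ small. We get $\square\hat Z>0$, which is a contradiction.

Let $\varsigma\to0$ and take the trace. At the base point this gives the desired inequality, with $2(1/T+\eta)R+8\eta^2e^{KT}$ in place of $\eta_0$. Choose $T$ large and then $\eta$ small.
\end{proof}

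\section{Calculations on the Bryant soliton}
\begin{lemma}\label{lem:bry}
The three-dimensional Bryant soliton satisfies $\partial_tR\le2R^2$.
\end{lemma}
\begin{proof}
Normalize so that $R+F^2=1$, where $F=|\nabla f|$. Let $k$ be the radial Ricci curvature, and let a prime denote the derivative in the distance from the tip. The soliton equations give
\[
F'=k,\qquad R'=-2kF,\qquad Fk'=-kF^2+\tfrac12(R-k)(R-3k),
\]
and $\partial_tR=2kF^2$. At the tip, $R=1$ and $k=1/3$.

Put $N=(1+5R)/2$ and $H_1=kN-R^2$. This vanishes at the tip, and
\[
FH_1'=-NkF^2+\tfrac12N(R-k)(R-3k)+kF^2(4R-5k).
\]
Where $H_1=0$, put $\rho=R/N$. Then the right side is $R^2F^2\left(-\frac34+\frac{15}4\rho-5\rho^2\right)$, which is negative away from the tip. Near the tip the right side is decreasing in $k$, so it is negative there whenever $H_1\ge0$. It follows that $H_1<0$ away from the tip. That is, $k<2R^2/(1+5R)$.

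Now $H_2=kF^2-R^2$ is negative at the tip. At a zero of $H_2$ we have $k=R^2/(1-R)$. The previous bound then forces $R<1/7$, and so $l=k/R<1/6$. At such a point
\[
H_2'=FR^2\left(-\tfrac12+2l+\tfrac72l^2\right)<0 .
\]
Hence $H_2<0$ everywhere.
\end{proof}

\end{document}
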